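\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sinf}{S_\infty}

\title[Counting minimal hypersurfaces of index one]{Counting closed minimal hypersurfaces of index one for arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Riemannian metric on a closed orientable three-manifold of positive simplicial volume has at least $e^{c\lambda\log\lambda}$ geometrically distinct closed minimal surfaces of Morse index one and area at most $\lambda$. This order is sharp when the surfaces are counted by the subgroups they carry. No genericity is assumed, and the proof extends up to dimension seven. In a closed hyperbolic three-manifold, the index one surfaces of genus at most $\gamma$ represent between $(c\gamma)^{2\gamma}$ and $(C\gamma)^{2\gamma}$ homotopy classes, and a sequence of them equidistributes.
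\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number of closed immersed minimal hypersurfaces of Morse index one in a closed Riemannian manifold $(M^{n+1},g)$, where $3\leq n+1\leq 7$.

Marques and Neves \cite{mn-one} proposed to count these hypersurfaces in terms of the topology of $M$. They proved that there are infinitely many if $g$ is bumpy and $M$ is an orientable three-manifold that admits no metric of positive scalar curvature. Their argument is by contradiction and gives no rate of growth. It also needs bumpiness, because in general a min-max hypersurface can be stable and degenerate. In particular it does not apply to a prescribed metric, such as the hyperbolic one.

We determine the order of growth, for every metric, on all closed orientable three-manifolds with a hyperbolic piece.

A minimal immersion $\psi:\Sigma\to M$ of a closed connected hypersurface is \emph{primitive} if it does not factor through a nontrivial covering. By unique continuation, a primitive immersion is determined by its image and has the volume of its image. Let $I_g(\lambda)$ be the number of conjugacy classes of subgroups $\psi_*\pi_1(\Sigma)<\pi_1(M)$, where $\psi$ is primitive and two-sided, of index one and volume at most $\lambda$. Different classes come from geometrically distinct hypersurfaces.

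\begin{thm}\label{main}
Let $M$ be a closed orientable three-manifold with positive simplicial volume. For every smooth metric $g$ on $M$ there are $c,C>0$ such that, for all large $\lambda$,
$$e^{c\lambda\log\lambda}\leq I_g(\lambda)\leq e^{C\lambda\log\lambda}.$$
\end{thm}

As in \cite{mn-one}, the hypersurfaces that we construct are virtually embedded: they lift to embeddings in finite covers.

For the hyperbolic metric we find the exact exponent in terms of the genus.

\begin{thm}\label{hyperbolic}
Let $M$ be a closed orientable hyperbolic three-manifold.
\begin{itemize}
\item[(i)] There are $c,C>0$ such that, for large $\gamma$, the number of homotopy classes of primitive two-sided minimal surfaces of index one and genus at most $\gamma$ lies between $(c\gamma)^{2\gamma}$ and $(C\gamma)^{2\gamma}$.
\item[(ii)] There is a sequence of primitive two-sided minimal surfaces of index one whose normalized area measures converge to the Haar measure on the Grassmann bundle of $M$.
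\end{itemize}
\end{thm}

Homotopy classes are taken up to reparametrization. The rate in (i) is the one that Kahn and Markovic \cite{km-count} found for essential surfaces, after work of Masters \cite{masters}. Calegari, Marques and Neves \cite{cmn} counted essential minimal surfaces by area. Those results concern surfaces obtained by minimization, which have index zero.

We also remove bumpiness from the theorem of Marques and Neves, outside the solvable geometries.

\begin{thm}\label{nonsolvable}
Let $M$ be a closed orientable three-manifold with a prime factor whose fundamental group is not virtually solvable. Then, for every smooth metric on $M$, there are primitive two-sided minimal surfaces of index one and arbitrarily large area.
\end{thm}

Some hypothesis is necessary, since positive scalar curvature bounds the area of such surfaces (see \cite{mn-one}). We do not settle the cases of flat, Nil and Sol factors, or the question from \cite{mn-one} of whether the surfaces can be embedded in $M$.

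Theorems \ref{main} and \ref{nonsolvable} follow from Theorem \ref{general}. In it, $[N]$ denotes the generator of the top integral cohomology group of $N$.

\begin{thm}\label{general}
Let $M^{n+1}$ be closed, $3\leq n+1\leq 7$. Suppose that a finite cover of $M$ has a map $f$ to a closed oriented hyperbolic $m$-manifold $N$ with $f^*[N]\neq 0$. Let $g$ be any smooth metric on $M$.
\begin{itemize}
\item[(i)] If $m=2$, there are primitive two-sided minimal hypersurfaces of index one and arbitrarily large volume.
\item[(ii)] If $m=3$, then $e^{c\lambda\log\lambda}\leq I_g(\lambda)\leq e^{C\lambda\log\lambda}$ for some $c,C>0$ and all large $\lambda$.
\end{itemize}
\end{thm}

Part (ii) applies to every metric on a closed arithmetic hyperbolic manifold of simplest type and of dimension $4$ to $7$. Indeed, such a manifold virtually retracts onto a totally geodesic three-manifold \cite{bhw}.

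The main step is Theorem \ref{neck}, which joins a large stable hypersurface to a smaller one that nearly touches it. The result has index one, is unstable in a single small ball, and remains a graph over the large hypersurface outside that ball. The unstable ball makes it primitive. The graph records which finite cover of a fixed stable hypersurface was used, and this gives the count.

Gluing constructions with catenoidal necks, such as \cite{ky}, require control of the kernel of the Jacobi operator. We have no such control, and we need estimates that are uniform over all covers. We use instead the Morse theory of Marques, Montezuma and Neves \cite{mmn}. Passing to covers and cutting along stable hypersurfaces follows \cite{mn-one} and Song \cite{song}.

Section 2 collects the variational tools. Section 3 contains the proof of Theorem \ref{neck}, and Section 4 constructs the stable hypersurfaces to which it is applied. Theorems \ref{main}, \ref{nonsolvable} and \ref{general} are proved in Section 5, and Theorem \ref{hyperbolic} in Section 6.

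\section{Preliminaries}

We write $|\Sigma|$ for the volume of a hypersurface. Sets are taken modulo null sets, and paths of sets are continuous in $L^1$. We regard $\partial E$ as a mod $2$ cycle and write $P(E)={\bf M}(\partial E)$ for its mass. If $E$ lies in a manifold with boundary $X$, then $\partial E$ includes the part contained in $\partial X$. We have
\begin{equation}\label{sub}
P(E\cup E')+P(E\cap E')\leq P(E)+P(E').
\end{equation}
The mean curvature $H$ is the divergence of the outward unit normal.

A set that minimizes perimeter in small balls has smooth minimal boundary. Embedded two-sided stable hypersurfaces with local volume bounds satisfy curvature estimates \cite{ss}. We also use Sharp's compactness theorem \cite{sharp}, which allows smoothly converging metrics. Embedded minimal hypersurfaces of bounded index and locally bounded volume subconverge to a smooth embedded minimal hypersurface with multiplicity. The convergence is smooth along the components of multiplicity one, and the two-sided components of higher multiplicity are stable.

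A set $E$ is an \emph{$r$-barrier} if $P(A\cup E;B)\leq P(A;B)$ whenever $B$ is a ball of radius $r$ and $E\setminus A\Subset B$. It is a \emph{barrier} if this holds for some $r>0$. We use the following facts.
\begin{itemize}
\item A domain with smooth cocompact boundary and $H\leq 0$ is a barrier, by a local calibration. By \eqref{sub}, so is a set that minimizes perimeter in balls of a fixed radius.
\item A countable union of $r$-barriers is an $r$-barrier, by iteration and lower semicontinuity.
\item Suppose $R$ minimizes perimeter among the sets that contain a barrier $E$ and are disjoint from a barrier $E'$. Then $R$ minimizes in small balls, because a local competitor $A$ can be replaced by $(A\cup E)\setminus E'$.
\end{itemize}

The next lemma is a version of the monotonization of sweepouts of Chambers and Liokumovich \cite{cl}.

\begin{lem}\label{nested}
Let $E_s$, $s\in[0,1]$, be a path of subsets of a compact manifold with $P(E_s)\leq b$. Then there is a decreasing path $E'_s$ with $P(E_s')\leq b$, $E'_0\supset E_0$ and $E'_1\subset E_1$.
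\end{lem}

\begin{proof}
Let $A_0\supset\dots\supset A_k$ and $E$ have perimeter at most $b$. Let $R$ minimize $P$ among the sets between $A_k\cap E$ and $A_k\cup E$. The sets $A_i\cap R$ and $E\cup R$ are competitors. By \eqref{sub}, the members of the chain
$$A_0\cup R\supset\dots\supset A_k\cup R\supset E\cap R$$
have perimeter at most $b$. The old consecutive differences do not grow, and the new one is contained in $A_k\setminus E$.

Apply this successively to the sets $E_{j/l}$, $0\leq j\leq l$. We get a decreasing chain from a superset of $E_0$ to a subset of $E_1$, whose steps tend to zero in volume as $l\to\infty$. Parametrize by volume and pass to a limit.
\end{proof}

Let $Y^{n+1}$ be closed and connected. We call a metric on $Y$ \emph{generic} if it is bumpy and the volumes of its connected closed embedded minimal hypersurfaces are rationally independent. Such metrics are dense \cite[Proposition 3.3]{mmn}. They have finitely many closed embedded minimal hypersurfaces of bounded index and volume. Let $\cZ^b$ be the space of mod $2$ boundaries in $Y$ of mass less than $b$, with the ${\bf F}$-metric. Mass is continuous in this metric.

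\begin{prop}\label{morse}
Suppose that the metric of $Y$ is generic.
\begin{itemize}
\item[(i)] Let $T_i\to T$ be cycles converging in the flat topology, with ${\bf M}(T_i)\leq b<b'$. For large $i$, an ${\bf F}$-continuous path of cycles of mass less than $b'$ joins $T_i$ to $T$. In particular, the ends of a path of sets with $P\leq b$ are joined in $\cZ^{b'}$.
\item[(ii)] A smooth stable minimal boundary is a strict local minimum of mass in the flat topology.
\item[(iii)] Let $c$ be the infimum of the $b$ for which $T_0$ and $T_1$ are joined in $\cZ^b$, and suppose $T_0,T_1\in\cZ^c$. Then there is a smooth embedded minimal boundary $\Sigma$, of index one and volume $c$, with the following property. Its small deformations along the first eigenfunction are joined in $\cZ^c$ to $T_0$ for one direction, and to $T_1$ for the other.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is the interpolation result \cite[Proposition A.2]{mn-index}. Part (ii) is the index zero case of \cite[Proposition 6.2]{mn-lower}.

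For (iii), let $s<c<t$ be close to $c$. A path from $T_0$ to $T_1$ defines a class in $H_1(\cZ^t,\cZ^s;\mathbb Z_2)$ with nonzero boundary in $H_0(\cZ^s;\mathbb Z_2)$. By \cite[Theorem 3.5]{mmn}, there is a minimal boundary of index one with volume in $[s,t)$. By finiteness there is one, $\Sigma$, of volume $c$. Proposition 3.6 and Claims 3.7 and 3.8 of \cite{mmn} state that, for suitable $s,t$ arbitrarily close to $c$, the only nonzero class is the deformation of $\Sigma$ along its first eigenfunction. Taking boundaries proves (iii).
\end{proof}

\section{Minimal hypersurfaces with one neck}

A \emph{collar} in $(M,g)$ is an immersion of $\Gamma_0\times[0,1]$, with $\Gamma_0$ a closed connected $n$-manifold, such that the slice $t=0$ is minimal and stable and the slices $t>0$ have $H>0$ with respect to $\partial_t$. We choose the coordinates so that the vertical segments $\{y\}\times[0,1]$ are orthogonal to the slices, and we call $t$ the height. The metric discs in a cover of $\Gamma_0$ are denoted by $D_\rho(q)$, and ambient balls by $B_\rho(q)$.

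\begin{thm}\label{neck}
Given a collar and a sufficiently small $\rho>0$, there is $\varepsilon>0$ with the following property. Let $M'$ be a finite cover of $M$ in which a connected finite cover $\Gamma\times[0,1]$ of the collar is embedded. Let $Z\subset M'\setminus\Gamma$ be a closed, connected, embedded, two-sided, stable minimal hypersurface that meets $\Gamma\times(0,\varepsilon)$. Suppose that $|\Gamma|\geq 10(|Z|+1)$.

Then there are a point $q\in\Gamma$ and a closed, connected, embedded, two-sided minimal hypersurface $S\subset M'$ of index one such that:
\begin{itemize}
\item[(a)] $|S|\leq|\Gamma|+2|Z|+2$;
\item[(b)] $S$ contains the graph of a function $u\geq0$ on $\Gamma\setminus D_\rho(q)$ with $u+|\nabla u|\leq\rho$;
\item[(c)] $S\cap B_\rho(q)$ is unstable.
\end{itemize}
\end{thm}

\begin{proof}
The constants $C$, $r_1$, $h_1$ below depend only on $(M,g)$ and the collar. The small parameters are chosen in the order $\rho,\kappa,h,\tau,r,\delta,\varepsilon$. None of them depends on $M'$, $\Gamma$ or $Z$.

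\medskip
\noindent{\it Step 1: a cobordism with a thin part.}
Cut $M'$ along $\Gamma\cup Z$ and take the piece that contains the slices of small positive height. Its boundary consists of $\Gamma$, one or two copies of $Z$, and possibly a second copy $\Gamma^-$ of $\Gamma$.

If $\Gamma^-$ occurs, attach to it a cylinder $\Gamma\times[0,3]$ whose part $\Gamma\times[0,1]$ is a new copy of the collar. The metric is smooth across $\Gamma^-$. Extend it so that:
\begin{itemize}
\item the slices $0<t\leq2$ have $H>0$;
\item every closed minimal hypersurface that meets the slice $t=2$ has volume greater than $2|\Gamma|$;
\item the slice $t=3$ is minimal and strictly stable, with volume less than $1$.
\end{itemize}
The first condition only asks that the volume forms of the slices increase. The second follows from the monotonicity formula if, near $t=2$, the metric is a large multiple of a fixed one. From now on, the words collar and height refer to the original collar.

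In the resulting manifold, minimize mass in the mod $2$ homology class of $\Gamma$. The boundary acts as a barrier, so the minimizer $Z_1$ is smooth and stable. Since $|Z_1|\leq2|Z|+1<|\Gamma|$, the maximum principle shows that $Z_1$ is disjoint from $\Gamma$. Let $X$ be the region bounded by $\Gamma\cup Z_1$. It is connected by minimality. Put $P_0=|\Gamma|+|Z_1|$. We call $E\subset X$ \emph{intact} if its characteristic function has trace $1$ on $\Gamma$. Every intact set has $P(E)\geq P_0$.

Let $B$ be a ball of small fixed radius centered at height less than $1/2$. Let $O$ be a component of $B\setminus(\Gamma\cup Z)$ in the collar. Comparing $X$ with $X\setminus O$ gives $|Z_1\cap\overline O|\leq C$. So $Z_1$ has curvature at most $C$ in this region.

Let $z(y)$ be the height at which the vertical segment over $y$ first meets $Z_1$. By the curvature bound and the strong maximum principle, there is $r_1>0$ such that, if $z(y)$ is small, then $z$ is smooth and small on $D_{r_1}(y)$. For $\sigma\leq r_1$, let $X_\sigma$ be obtained from $X$ by removing the region under the graph of $z$ over $D_\sigma(y)$. Then
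\begin{equation}\label{hole}
P(X_\sigma)\leq P_0-|D_\sigma(y)|+o(1)\qquad\text{as }z(y)\to0.
\end{equation}
By hypothesis $z(y)<\varepsilon$ for some $y$. Hence, if $\delta$ and then $\varepsilon$ are small, there is a path from $X$ to a set with $P<P_0-2\delta$ along which $P<P_0+\delta/2$.

\medskip
\noindent{\it Step 2: a generic closed manifold.}
Choose a smooth function $\phi$ on $X$ that equals $t^2$ near $\Gamma$ and the squared distance to $Z_1$ near $Z_1$. For small $s>0$, the boundary $\partial X$ is strictly stable for $e^{2s\phi}g$. The slices of the collar in $X$ then have mean curvature at least a positive multiple of $t$.

Attach $\partial X\times[0,2]$ to $X$ so that the slices $t>0$ have $H>0$, starting with graphs of multiples of the first eigenfunctions. Close up with a second copy of $X$, and call the result $Y$. On $\partial X\times[1,2]$ and on the second copy, take a large multiple of a fixed metric. Then:
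\begin{itemize}
\item Every closed minimal hypersurface of volume less than $2P_0$ lies in $X$, by monotonicity and the maximum principle.
\item There is a Lipschitz retraction $Y\to X$ that does not increase $n$-volumes. It projects the cylinder along the curves orthogonal to the slices, and folds the second copy onto $X$.
\end{itemize}

All these properties persist under small perturbations, after a diffeomorphism close to the identity that makes $\partial X$ minimal again. So they hold for generic metrics $g'$ on $Y$ whose restrictions to $X$ are arbitrarily close to $g$. We choose $g'$ after $X$, and work with $g'$ until Step 6. We may assume that intact sets have $P>P_0-\delta$, and that the path of Step 1 keeps its properties. We call $E\subset X$ \emph{low} if $P(E)\leq P_0-\delta$.

\medskip
\noindent{\it Step 3: the mountain pass.}
We first show that an intact set $E$ with $P(E)<b\leq P_0+\delta$ is joined in $\cZ^b$ to an intact set with smooth stable minimal boundary. This is a constrained minimization, as in \cite{mn-one}.

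Put $P'(A)=|\Gamma|+{\bf M}(\partial A+\Gamma)$. Then $P'\geq P$, with equality on intact sets. Fix $b'\in(P(E),b)$. Minimize $P'$ among the sets that are joined to $E$ by a path in $X$ with $P'<b'$. By Proposition \ref{morse}(i) and the retraction, the minimum is attained at a local minimizer $A$ of $P'$. The cycle $\partial A+\Gamma$ is then smooth, minimal and stable. Its volume is less than $|\Gamma|$, so it is disjoint from $\Gamma$. Thus $A$ is intact, as required.

Let $\mathcal A$ be the finite family of intact sets with stable minimal boundary and $P<P_0+\delta$. It contains $X$. Let $c$ be the infimum of the $b$ such that a member of $\mathcal A$ is joined in $\cZ^b$ to a low set. By Step 1, $c<P_0+\delta$. By the previous paragraph,
\begin{equation}\label{apart}
\text{no intact set is joined in $\cZ^c$ to a low set.}
\end{equation}

A single $A\in\mathcal A$ works for all $b>c$, and $P(A)<c$ by Proposition \ref{morse}(ii). By compactness and Proposition \ref{morse}(i), the low sets lie in finitely many path components of $\cZ^{P(A)}$. So a single low set also works for all $b>c$.

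Proposition \ref{morse}(iii) now gives a minimal boundary $\Sigma$ of index one and volume $c$. By Step 2, $\Sigma=\partial E_*$ with $E_*\subset X$. Its small deformations bound sets $E_-$ and $E_+$, which are joined in $\cZ^c$ to $A$ and to a low set, respectively. They are images of $E_*$ under diffeomorphisms of $X$ that are arbitrarily close to the identity and fix $\partial X$. By \eqref{apart}, $E_+$ is not intact, and so neither is $E_*$. By the maximum principle, $E_*$ misses a neighborhood of $\Gamma$.

Retract the path from $A$ to $E_-$ into $X$ and apply Lemma \ref{nested}. This gives a decreasing path $E'_s$ with $P\leq b<c$, such that $E'_0$ is intact and $E'_1\subset E_-$. Let $R$ minimize $P$ among the supersets of $E'_1$ in $X$. By \eqref{sub}, the path $E'_s\cup R$ has $P\leq b$. It joins an intact set to $R$, so $R$ is not low.

Hence no superset of $E'_1$ is low. Another use of \eqref{sub} gives $P(E'_s\cup E_-)<P_0+3\delta$. Moving $E_-$ back to $E_*$, we obtain the two properties that we need:
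\begin{equation}\label{min}
P(E)>P_0-2\delta\quad\text{whenever }E_*\subset E\subset X,
\end{equation}
\begin{equation}\label{path}
\text{a path of such sets with $P<P_0+4\delta$ joins an intact set to $E_*$.}
\end{equation}

\medskip
\noindent{\it Step 4: the first sheet.}
We claim that there is $h_1>0$ with the following property. Given $r>0$, if $\delta$ is small, there is a disc $D=D_r(q)$ such that $\Sigma\cup Z_1$ is locally a graph of slope at most $C\sqrt t+r$ at each of its points of height $t\leq h_1$ over $\Gamma\setminus D$.

A hypersurface of bounded curvature that lies on one side of $\Gamma$ has slope at most $C\sqrt t$ at small heights. This proves the claim for $Z_1$.

For $\Sigma$, apply \eqref{min} to $E_*\cup(O\cap X)$, with $O$ as in Step 1. This gives $|\Sigma\cap\overline O|\leq C$. Consider any sequence of our data with $\delta\to0$ and $g'-g\to0$, and a local limit of the hypersurfaces $\Sigma\cap\overline O$. A component of the limit is stable if it has higher multiplicity or is also a limit of sheets of $\partial X$. Otherwise it is the smooth limit of an isolated sheet, which can be pushed into $X\setminus E_*$. By \eqref{min} it is stable in this case too.

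So the limit has bounded curvature and satisfies the slope bound. If the bound fails along the sequence, the convergence is not smooth at the corresponding limit point. Hence, for any $r'>0$ and small $\delta$, each point where the bound fails is the center of a ball of radius $r'$ in which $\Sigma$ is unstable. Since $\Sigma$ has index one, any two of these balls meet. The claim follows by taking $r'\ll r$.

For $y\in\Gamma\setminus D$, let $u(y)>0$ be the minimum of $h_1$ and the height at which the vertical segment first meets $\Sigma\cup Z_1$. Then $u$ is continuous and
\begin{equation}\label{slope}
|\nabla u|\leq C\sqrt u+r.
\end{equation}

Suppose that $u(y)$ is very small and $(y,u(y))\in Z_1$. By connectedness, $u=z$ on $D_{r_1}(y)\setminus D$. Remove from $X$ the region under this part of the graph. As in \eqref{hole}, we get a superset of $E_*$ that violates \eqref{min}. So, after decreasing $h_1$, the graph of $u$ over $\{u<h_1\}$ lies in $\Sigma\setminus Z_1$. The region
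$$V=\{(y,t):y\in\Gamma\setminus D,\ 0<t<u(y)\}$$
is disjoint from $E_*$, and $E_*$ lies immediately above it wherever $u<h_1$.

\medskip
\noindent{\it Step 5: the first sheet stays close to $\Gamma$.}
Let $V'$ be the region over $D$ below the height $\min(z,h_1)$. It covers the lateral boundary of $V$, and $P(V')\leq Cr$. Put $\eta=4\delta+Cr$. Call $E$ \emph{admissible} if $E_*\cup V'\subset E\subset X$, and \emph{good} if moreover $P(E)\leq P_0+\eta$. Admissible sets have $P\geq P_0-\eta$. By \eqref{path}, a path of good sets joins an intact set to $E_*\cup V'$.

\medskip
{\bf Claim 1.} Given $\kappa>0$, let $h$ be small and $\eta\leq h^{n+1}$. For every good $E$ and $y\in\Gamma$, there is $a\in[0,\infty]$ such that $V\setminus E$ and $V\cap\{t<a\}$ differ by volume at most $\kappa h^{n+1}$ in $D_h(y)\times(0,3h)$. If $E$ is intact, we can take $a=0$.
\medskip

Take a sequence of counterexamples with $h\to0$, and rescale by $1/h$ at $y$. By \eqref{slope}, the sets $V$ subconverge to a Euclidean slab $\{0<t<a_*\}$, where $a_*\in[0,\infty]$. We may assume $a_*>0$.

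A change of $E$ inside $V$ and below the height $h_1$ changes the perimeters of $E$ and of $\{t>0\}\setminus(V\setminus E)$ by the same amount. So the latter sets are minimizing for such changes, up to an error that tends to zero after rescaling. They subconverge, together with their perimeter measures, to a set that minimizes perimeter between $\{t>a_*\}$ and $\{t>0\}$.

Since half-spaces are minimizing, the limit minimizes perimeter without constraints. It is therefore empty or a half-space $\{t>a\}$. If the sets $E$ are intact, the limit perimeter measure charges $\{t=0\}$, so $a=0$. This contradiction proves Claim 1.

Put $v(E)=\vol\big((V\setminus E)\cap\{h<t<2h\}\big)$.

\medskip
{\bf Claim 2.} Let $\kappa$ be small, and fix $h$ as in Claim 1. If $\tau$ and $\eta$ are small, and $E$ is a good set that is intact or has $v(E)\leq\tau$, then $v(E)\leq2h\eta$.
\medskip

We first prove that, for all $y\in\Gamma$,
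\begin{equation}\label{local}
\vol\big((V\setminus E)\cap(D_h(y)\times(h/2,3h))\big)\leq C\kappa h^{n+1}.
\end{equation}
If $E$ is intact, this is Claim 1. Otherwise, choose $s\in(h,2h)$ such that the slice of $V\setminus E$ at height $s$ has volume at most $C\tau/h$. Let $U=(V\setminus E)\cap\{t<s\}$. The set $E\cup U$ is admissible, and the part of $\partial U$ in $\{0<t<s\}$ lies in $\partial E$. The divergence theorem for the unit normal of the slices gives
$$\int_UH\leq P(E)-P(E\cup U)+C\tau/h\leq2\eta+C\tau/h.$$

On $\{h/2<t<h\}$, the function $H$ has a positive lower bound that depends only on $h$ and the collar. So $V\setminus E$ has volume at most $\kappa h^{n+1}$ in this layer, if $\tau$ and $\eta$ are small. The set $V\cap\{t<a\}$ is a subgraph. Its volume in $D_h(y)\times(h/2,3h)$ is therefore at most $C$ times its volume in $D_h(y)\times(h/2,h)$. Claim 1 now gives \eqref{local}.

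We finish by penalization, as in the selection principle of \cite{cicalese}. Let $E'$ minimize $P(E')+h^{-1}\vol(E'\triangle E)$ among admissible sets. Then $\vol(E'\triangle E)\leq2h\eta$, so it suffices to show that $v(E')=0$.

Suppose not. Let $x$ be a density point of $V\setminus E'$ with height in $(h,2h)$, and put $\mu(\sigma)=\vol((V\setminus E')\cap B_\sigma(x))$. Compare $E'$ with $E'\cup(V\cap B_\sigma(x))$ and use the isoperimetric inequality. This gives
$$C^{-1}\mu^{n/(n+1)}\leq2\mu'+\mu/h$$
for $\sigma$ up to a small fixed multiple of $h$. In this range the last term is absorbed by the left side. Integrating, we find that $\mu$ reaches $C^{-1}h^{n+1}$. For small $\kappa$ and $\eta$ this contradicts \eqref{local}, and Claim 2 follows.

Take $2h\eta<\tau<\kappa h^{n+1}$. The function $v$ is continuous along the path of good sets, so Claim 2 gives $v(E_*\cup V')<\tau$. In other words,
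$$\vol(V\cap\{h<t<2h\})<\kappa h^{n+1}.$$
By \eqref{slope}, $u<2h$ on all of $\Gamma\setminus D$. Hence one component of $\Sigma$ contains the whole graph of $u$.

\medskip
\noindent{\it Step 6: return to the metric $g$.}
Keep $X$ and the parameters fixed, and let $g'=g_i\to g$ on $X$. The components $S_i$ just found subconverge, with multiplicity, to a connected $g$-minimal hypersurface $S\subset X$. It contains a graph over $\Gamma\setminus D_r(q)$, for some $q$, that satisfies $u\leq2h$ and \eqref{slope}. This gives (b) if $h$ and $r$ are small.

Vertical projection does not increase volume, so $|S|\geq|\Gamma|-1$. On the other hand,
$$|S_i|\leq|\Gamma|+2|Z|+2\leq\tfrac65|\Gamma|.$$
So the multiplicity is one and the convergence is smooth. Thus $S$ is two-sided, has index at most one, and satisfies (a).

Suppose that $S\cap B_\rho(q)$ is stable. Then the sheet containing the graph has curvature at most $C/\rho$ near $q$. Since $h,r\ll\rho$ and this sheet lies on one side of $\Gamma$, the graph extends across $D_r(q)$. So $S$ is a graph over $\Gamma$. For large $i$, $S_i$ is then the graph of a positive function on $\Gamma$. At its highest point we contradict the positivity of the mean curvature of the slices for $g_i$. This proves (c), and shows that the index is one.

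Being unstable, $S$ is disjoint from $\partial X$. By (a), it does not reach the slice $t=2$ of the cylinder attached to $\Gamma^-$. By the maximum principle it is disjoint from that cylinder. Therefore $S$ is embedded in $M'$.
\end{proof}

\section{Stable hypersurfaces and finite covers}

Let $f:M\to N=\HH^m/G$ satisfy $f^*[N]\neq0$, where $m\in\{2,3\}$. The image of $\pi_1(M)$ has finite index in $G$, since an infinite cover of $N$ has no top cohomology. After lifting $f$, we assume that $f_*$ is onto.

Let $\hat M\to M$ be the induced cover with group $G$. The lift $\hat f:\hat M\to\HH^m$ is an equivariant quasi-isometry. We use it to compactify $\hat M$ by the sphere at infinity $\Sinf$. The accumulation set of $E\subset\hat M$ in $\Sinf$ is denoted by $E^\infty$.

A \emph{wall} is a pair $(J,\Omega)$ with the following properties. The subgroup $J<G$ is nontrivial and convex cocompact. The set $\Omega$ is an invariant component of its domain of discontinuity, $\partial\Omega$ is its limit set, and $\overline\Omega\neq\Sinf$. The wall is \emph{simple} if $J$ is a quasi-Fuchsian closed surface group ($m=3$) or is cyclic ($m=2$). For $m=2$, the word disc means arc. We use these facts.
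\begin{itemize}
\item[(G1)] Given two disjoint closed round discs in $\Sinf$, there is a simple wall such that $\Omega$ contains the first and $\overline\Omega$ misses the second. For $m=3$ this is due to Kahn and Markovic \cite{km}; see \cite{cf} for this formulation.
\item[(G2)] The group $G$ is residually finite. A finitely generated subgroup with nonempty domain of discontinuity is convex cocompact, separable, and a retract of a subgroup of finite index (\cite{scott,agol,hw}; see \cite{afw}). Double cosets of two such subgroups are separable \cite{minasyan}.
\end{itemize}

\begin{lem}\label{separate}
If $K_1,K_2\subset\Sinf$ are disjoint closed Jordan discs, there is a wall $(J,\Omega)$ with $K_2\subset\Omega$ and $K_1\cap\overline\Omega=\emptyset$.
\end{lem}

\begin{proof}
For $m=2$ this is (G1). Let $m=3$, and choose a Jordan curve that separates $K_1$ from $K_2$. Take a minimal finite cover of the curve by small discs $\Omega_i$ of simple walls. Then $\bigcup\partial\Omega_i$ is connected and separates $K_1$ from $K_2$. Cover $K_1\cup K_2$ by finitely many small discs $\Omega'_j$ of simple walls.

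Let $W_i$ and $W'_j$ be the closed $1$-neighborhoods of the convex hulls of $\partial\Omega_i$ and $\partial\Omega_j'$. The union of the $W_i$ is connected. If the discs are small, it misses every $W_j'$.

The elements $\sigma\in G$ with $\sigma W_i\cap W'_j\neq\emptyset$ form finitely many double cosets, none containing the identity. By (G2), a subgroup $G'$ of finite index avoids them for all $i,j$. Let $W$ be the component of $G'\cdot\bigcup W_i$ that contains $\bigcup W_i$. Its stabilizer in $G'$ acts cocompactly on $W$. So this stabilizer is finitely generated, and its limit set is the accumulation set of $W$.

This limit set contains each $\partial\Omega_i$. It misses each $\Omega'_j$, because $W$ cannot cross $W_j'$. Hence the stabilizer is convex cocompact, and $K_1$ and $K_2$ lie in different components of its domain of discontinuity. Let $\Omega$ be the component containing $K_2$, and let $J$ be the subgroup that preserves it. Since $\Omega/J$ is a closed surface, $J$ is finitely generated with limit set $\partial\Omega$.
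\end{proof}

For a wall $(J,\Omega)$, take the component facing $\Omega$ of the complement of the $1$-neighborhood of the convex hull of $\partial\Omega$. A \emph{half-space} for the wall is a $J$-invariant subset of $\hat M$ that differs from the preimage of this component by a set bounded modulo $J$.

\begin{lem}\label{halfspace}
Let $(J,\Omega)$ be a wall.
\begin{itemize}
\item[(i)] There is a half-space with smooth boundary and $H<0$.
\item[(ii)] Let $E,E'$ be $J$-invariant barriers. Suppose that some half-space of finite perimeter in $\hat M/J$ contains $E$ and misses $E'$. Then there is one of least perimeter in $\hat M/J$, and its boundary is smooth and minimal.
\end{itemize}
\end{lem}

\begin{proof}
The manifold $\hat M/J$ has bounded geometry. It is quasi-isometric to $\HH^m/J$, whose Cheeger constant is positive. By \cite{kanai}, there is $C$ such that $\vol(A)\leq CP(A)$ for all sets of finite volume in $\hat M/J$.

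Fix a smooth half-space $R_0$. Among the sets with $\vol(R\triangle R_0)<\infty$ in $\hat M/J$, minimize
$$P(R)+\theta\big(\vol(R\setminus R_0)-\vol(R_0\setminus R)\big).$$
In (i) take $\theta=1/(2C)$. In (ii) take $\theta=0$ and impose the constraints. The isoperimetric inequality bounds $\vol(R\triangle R_0)$ along a minimizing sequence. It also shows that the part escaping to infinity contributes a nonnegative amount. So there is a minimizer.

Its boundary is smooth, with $H=-\theta$ and finite volume. It is compact by the monotonicity formula. Hence $R\triangle R_0$ has compact boundary and finite volume, and so is bounded.
\end{proof}

\begin{prop}\label{touch}
Let $(J,\Omega)$ be a simple wall. There is a connected embedded minimal hypersurface $\hat\Gamma\subset\hat M$, cocompact under a subgroup of finite index in $J$, whose quotient is the zero slice of a collar embedded in $\hat M/J$.

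Moreover, for every $\varepsilon>0$ there is a connected, embedded, two-sided minimal hypersurface $\hat Z\subset\hat M\setminus\hat\Gamma$ such that:
\begin{itemize}
\item $\hat Z$ is cocompact under a subgroup of $G$, with stable quotient;
\item $\hat Z$ meets the lifted collar at a height less than $\varepsilon$;
\item $\hat Z^\infty\cap\partial\Omega=\emptyset$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Q_0$ be a half-space for $(J,\Omega)$ with $H<0$, and put $\Omega^*=\Sinf\setminus\overline\Omega$. We begin by covering $\Omega^*$ with half-spaces, by an argument like that of \cite{bw}.

Each $\xi\in\Omega^*$ is a conical limit point of $G$. So there are $\sigma_k\in G$ and $a\neq b$ in $\Sinf$ such that $\sigma_k\xi\to a$, while $\sigma_k\to b$ locally uniformly away from $\xi$. Take a half-space with $H<0$ for a wall whose domain contains $a$ and has closure missing $b$. Translate it by $\sigma_k^{-1}$, with $k$ large. The result contains a neighborhood of $\xi$, and its closure in $\hat M\cup\Sinf$ misses that of $Q_0$.

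Since $\Omega^*/J$ is compact, the $J$-translates $L_1,L_2,\dots$ of finitely many of these sets contain neighborhoods of all the points of $\Omega^*$. They form a locally finite family. Their union $L$ is a barrier, and is a half-space for $(J,\Omega^*)$.

\medskip
{\bf Claim.} There is a half-space $Q$ for $(J,\Omega)$, with smooth stable minimal boundary and disjoint from $L$, that contains every barrier disjoint from $L$.
\medskip

Let $E$ be a barrier disjoint from $L$. Lemma \ref{halfspace}(ii) gives a minimizer that contains $Q_0\cup JE$ and misses $L$. Its boundary does not touch $L$, by the maximum principle. So it can be pushed outward, and is therefore stable. Its volume in $\hat M/J$ is at most $P(L/J)$.

These minimizers are themselves barriers, so any two are contained in a third. Take an increasing sequence of them whose volumes in $(\hat M\setminus Q_0)/J$ tend to the supremum. By curvature estimates, the limit $Q$ has smooth minimal boundary. So $Q$ is a barrier, and by maximality it is one of the minimizers. For the same reason, the minimizer associated with $Q\cup E$ equals $Q$. This proves the claim.

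We next find a component of $\partial Q$ whose stabilizer has finite index in $J$. Write $\HH^m/J=F\times\mathbb R$, and let $f_J:\hat M/J\to\HH^m/J$ be the lift of $f$. Let $\omega$ and $\alpha$ generate $H^{m-1}(F\times\mathbb R)$ and $H^1_c(F\times\mathbb R)$. The class $f_J^*\alpha$ is dual to $\partial Q/J$, up to sign.

Suppose that all the stabilizers have infinite index. On each component of $\partial Q/J$, the map $f_J$ then factors through an infinite cover of $F\times\mathbb R$. So $f_J^*\omega$ vanishes on $\partial Q/J$, and $f_J^*(\alpha\smile\omega)=0$ in $H^m_c(\hat M/J)$. But summation over the fibers of $\hat M/J\to M$ takes this class to $\pm f^*[N]\neq0$. Hence the required component $\hat\Gamma$ exists, and $\hat\Gamma^\infty=\partial\Omega$.

The quotient of $\hat\Gamma$ is stable. It therefore has a neighborhood foliated by hypersurfaces on each of which $H$ is positive, negative or zero. In the strictly stable case one uses graphs of the first eigenfunction. In the degenerate case this is the foliation obtained from the implicit function theorem in \cite{song}. A nearby leaf outside $Q$ with $H\leq0$ would give a barrier larger than $Q$ and disjoint from $L$. So the leaves outside $Q$ form a collar.

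It remains to construct $\hat Z$. By Lemma \ref{separate}, for each $j$ there is a wall $(J_j,\Omega_j)$ with
$$L_1^\infty\cup\dots\cup L_j^\infty\subset\Omega_j,\qquad\overline\Omega\cap\overline{\Omega_j}=\emptyset.$$
The closure of $Q\cup L_1\cup\dots\cup L_j$ misses the limit set of $J_j$. By residual finiteness, we can replace $J_j$ by a subgroup of finite index whose nontrivial elements move this closure off itself. Lemma \ref{halfspace}(ii) then gives a half-space $R_j$ that contains $J_j(L_1\cup\dots\cup L_j)$ and misses $J_jQ$. As before, its boundary does not touch the first of these sets, so $\partial R_j/J_j$ is stable.

The sets $R_j$ minimize perimeter in balls of a radius independent of $j$. So does a subsequential limit $R$, which contains $L$ and misses $Q$. The complement of $R$ is thus a barrier disjoint from $L$. By the claim it equals $Q$.

Hence, for large $j$, a component $\hat Z$ of $\partial R_j$ passes as close as we like to a given point of $\hat\Gamma$. We have $\hat Z^\infty\subset\partial\Omega_j$, so $\hat Z\neq\hat\Gamma$. By the maximum principle they are disjoint.
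\end{proof}

\begin{prop}\label{covers}
Let $\hat\Gamma$ and $\varepsilon$ be as in Proposition \ref{touch}. There are subgroups of finite index $A<J$ and $G_1<G$, and a retraction $\pi:G_1\to A$, with the following property. For every $K<A$ of finite index, the finite cover $M_K=\hat M/\pi^{-1}(K)$ contains:
\begin{itemize}
\item the embedded collar of $\Gamma_K=\hat\Gamma/K$;
\item a closed, connected, embedded, two-sided, stable minimal hypersurface $Z$, of volume independent of $K$, that misses $\Gamma_K$ and meets the collar at a height less than $\varepsilon$.
\end{itemize}
\end{prop}

\begin{proof}
We use the Klein combination argument. Let $\mathcal C$ be the lifted collar of $\hat\Gamma$. Choose small disjoint neighborhoods $O$ of $\partial\Omega$ and $O'$ of $\hat Z^\infty$ in $\hat M\cup\Sinf$, such that $O\cap\hat Z=\emptyset$ and $O'\cap\mathcal C=\emptyset$.

All but finitely many elements of the stabilizer of $\hat\Gamma$ in $J$ map the complement of $O$ into $O$. Let $A$ be a subgroup of finite index all of whose nontrivial elements do so. Define $A'$ in the same way for $\hat Z$ and $O'$. If $\hat Z$ is compact, $A'$ is trivial.

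The group generated by $A$ and $A'$ is $A*A'$, and its domain of discontinuity is nonempty. Consider reduced words.
\begin{itemize}
\item A word that begins and ends in $A'$ maps $\mathcal C$ into $O'$.
\item A word that begins and ends in $A$ maps $\hat Z$ into $O$.
\item A word that begins in $A'$ and ends in $A$ maps $\hat Z$ into $O'$.
\end{itemize}
So $\mathcal C/A$ and $Z=\hat Z/A'$ are embedded in $\hat M/(A*A')$, and $Z$ misses $\hat\Gamma/A$.

By (G2), there is a subgroup $G_1>A*A'$ of finite index that retracts onto $A*A'$, and such that the compact set $(\mathcal C/A)\cup Z$ embeds in $\hat M/G_1$. Let $\pi$ be this retraction followed by $A*A'\to A$. The group $\pi^{-1}(K)$ contains $A'$ and meets $A$ in $K$. This proves the proposition.
\end{proof}

\section{Volume growth and three-manifolds}

\begin{proof}[Proof of Theorem \ref{general}]
Apply Section 4 to the given finite cover of $M$ and to any simple wall. Fix a small $\rho$, less than the injectivity radius of $M$. Take $\varepsilon$ from Theorem \ref{neck}, and then $A$ from Proposition \ref{covers}.

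If $K<A$ has index $d$, then $|\Gamma_K|=d|\Gamma_A|$. For large $d$, Theorem \ref{neck} gives a hypersurface $S_K\subset M_K$ of index one with
\begin{equation}\label{volume}
d|\Gamma_A|-C\leq|S_K|\leq d|\Gamma_A|+C,
\end{equation}
where $C$ does not depend on $K$.

The projection $\psi_K:S_K\to M$ is primitive. To see this, let $U$ be an unstable component of $S_K\cap B_\rho(q)$. It is a component of the preimage of a ball in $M$, and $\psi_K$ is injective on it. If $\psi_K$ factored through a nontrivial covering, another component of this preimage would be a finite cover of $\psi_K(U)$. It would also be unstable, and the index would be at least two. Together with \eqref{volume}, this proves (i).

Now let $m=3$. Then $A$ is an orientable surface group of some genus $\gamma_0\geq2$. The number of its subgroups of index $d$ is asymptotic to $2d\,(d!)^{2\gamma_0-2}$ \cite{mp}.

Put $M_1=\hat M/G_1$, and consider the composition
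$$\pi_1(S_K)\to\pi_1(M_1)\to G_1\to A.$$
Its image lies in $K$, because $S_K\subset M_K$. It contains $K$, because $S_K$ contains a graph over the complement of a disc in $\Gamma_K$. So the conjugacy class of the image of $\pi_1(S_K)$ in $\pi_1(M_1)$ determines $K$ up to conjugacy.

A conjugacy class of subgroups of $\pi_1(M)$ splits into at most $[\pi_1(M):\pi_1(M_1)]$ classes under $\pi_1(M_1)$. Also, $K$ has at most $d$ conjugates in $A$. For large $d$, the immersions $\psi_K$ therefore give at least
\begin{equation}\label{number}
C^{-1}(d!)^{2\gamma_0-2}
\end{equation}
conjugacy classes of subgroups of $\pi_1(M)$. By \eqref{volume}, this is the lower bound in (ii).

The upper bound holds for all connected closed minimal immersions $\psi$ of volume at most $\lambda$. Fix a Dirichlet domain for $\pi_1(M)$, and take as generators the finitely many elements that move it to a touching tile. Lift $\psi$ to the cover with group $\psi_*\pi_1(\Sigma)$. By the monotonicity formula, the lift meets at most $C\lambda$ tiles.

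These tiles span a connected subgraph of the Schreier graph, whose loops give the whole group $\psi_*\pi_1(\Sigma)$ up to conjugacy. The subgraph is determined by one partially defined map of its vertices for each generator. There are at most $e^{C\lambda\log\lambda}$ such graphs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Sun \cite{sun} proved that a closed oriented three-manifold of positive simplicial volume has a finite cover with a degree one map to any given closed oriented three-manifold. Take the target to be hyperbolic, and apply Theorem \ref{general}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsolvable}]
If the simplicial volume is positive, use Theorem \ref{main}. Otherwise, by geometrization, the given prime factor has a Seifert piece with hyperbolic base. The subgroups of finite index in such a piece are separable \cite[Theorem A]{wz}. So a finite cover of $M$ contains a product $F\times S^1$, where $F$ is a compact orientable surface with boundary, of genus at least two, and the fiber is not null-homotopic.

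By residual finiteness, the fiber is nontrivial in some finite quotient of the fundamental group. Pass to the preimage of the cyclic group that it generates. The corresponding cover $M'$ contains a product $F'\times S^1$ of the same kind, whose fiber is nonzero in $H_1(M';\mathbb Z)$.

Let $N$ be a closed surface of genus two. Define $f:M'\to N$ on $F'\times S^1$ as the projection to $F'$, followed by a degree one map $(F',\partial F')\to(N,\text{point})$. Extend it by a constant. The class $f^*[N]$ is Poincar\'e dual to the fiber, so it is nonzero. Theorem \ref{general}(i) applies.
\end{proof}

\section{Genus and equidistribution for hyperbolic metrics}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Al Assal \cite[Theorem 1.1]{assal} constructed connected closed essential minimal surfaces in $M$ that are asymptotically Fuchsian, and whose normalized area measures converge to the Haar measure. Their principal curvatures tend to zero \cite{seppi}. We may take them to be orientable.

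Let $\Sigma_0$ be one of them, with principal curvatures in $(-1,1)$ and fundamental group $J$. It is the only closed minimal surface in $\HH^3/J$ \cite{uhlenbeck}. Apply Sections 4 and 5 with $f$ the identity and with this $J$. Then $\Gamma_K$ is the cover of $\Sigma_0$ with group $K$.

Let $d\to\infty$ and then $\rho\to0$. By parts (a) and (b) of Theorem \ref{neck}, the normalized area measures of the surfaces $S_K$ converge to that of $\Sigma_0$. A diagonal argument proves (ii).

For the lower bound in (i), fix $\rho$. We claim that
\begin{equation}\label{genus}
\operatorname{genus}(S_K)\leq d(\gamma_0-1)+C,
\end{equation}
with $C$ independent of $K$. Let $S'$ be the complement in $S_K$ of the graph over $\Gamma_K\setminus D_{3\rho}(q)$. Its area is bounded. The surface $S_K$ is stable outside $B_\rho(q)$, so the curve $\partial S'$ has bounded total curvature. By monotonicity, $|S_K\cap B_\sigma(x)|\leq C\sigma^2$ for all $x$ and all $\sigma\leq4\rho$.

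Let $\sigma\leq\rho$ be the infimum of the radii of the balls in which $S_K$ is unstable. Choose $x$ such that $S_K$ is unstable in $B_{2\sigma}(x)$. The ball $B_{4\sigma}(x)$ is covered by a bounded number of balls of radius $\sigma/4$, whose doubles are stable. So the integral of the squared second fundamental form over $B_{4\sigma}(x)$ is bounded.

The surface is also stable outside $B_{2\sigma}(x)$. Use a test function that vanishes in this ball, equals $1$ on $S'\setminus B_{4\sigma}(x)$, and is cut off on the graph over $D_{4\rho}(q)\setminus D_{3\rho}(q)$. Its Dirichlet energy is bounded. Hence $S'$ has bounded total curvature, and $\chi(S')\geq-C$ by Gauss--Bonnet. Since $\chi(S_K)=\chi(\Gamma_K)-1+\chi(S')$, this proves \eqref{genus}.

Given a large $\gamma$, take $d=\lfloor(\gamma-C)/(\gamma_0-1)\rfloor$. By \eqref{number} and Stirling's formula, we obtain at least $(c\gamma)^{2\gamma}$ homotopy classes.

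We prove the upper bound for all connected closed orientable minimal surfaces $\Sigma$ of genus $k\leq\gamma$. As in \cite{masters,km-count}, we encode them by labeled graphs. The area of $\Sigma$ is at most $4\pi\gamma$, and its intrinsic balls of a small fixed radius have area bounded below. So $\Sigma$ has a net of bounded mesh with $l\leq C\gamma$ points.

Take a fine triangulation in which each vertex is joined to the net by an edge path of bounded length. Choose a forest of shortest paths rooted at the net. Add $l-1$ edges to get a spanning tree, and then $2k$ edges so that the complement is a disc. Discard the edges of the forest that do not lie between a root and an endpoint of an added edge. Then suppress the vertices of degree two that are neither roots nor such endpoints. We obtain a graph with $e\leq C\gamma$ edges of bounded length, whose complement is a disc.

Let $b_k(e)$ be the number of ways of gluing a $2e$-gon into an orientable surface of genus $k$. The Harer--Zagier recursion \cite{hz} is
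$$(e+1)\,b_k(e)=2(2e-1)\,b_k(e-1)+(e-1)(2e-1)(2e-3)\,b_{k-1}(e-2).$$
By induction, $b_k(e)\leq4^e\,e^{3k}/k!$. So there are at most $(C\gamma)^{2\gamma}$ possibilities for the embedded graph.

Join the image of each vertex to a base point of $M$ by a shortest path. Each edge is then labeled by an element of a fixed finite subset of $\pi_1(M)$. There are at most $C^\gamma$ labelings. Since $M$ is aspherical, the labeled graph determines the homotopy class. This completes the proof.
\end{proof}

\end{document}
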